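\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[theo]{Remark}
\newtheorem{settings}[theo]{Notations and Settings}
\newtheorem{definition}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\BK}{\mathbb K}
\newcommand{\CA}{\mathcal A}
\newcommand{\CV}{\mathcal V}
\newcommand{\KO}{\mathbf K_0}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\la}{\lambda}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Realization of almost unperforated refinement monoids]
{Realization of almost unperforated refinement monoids by Von Neumann regular algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 16E50; Secondary 16E20, 19A49, 06F05, 06F20}
\keywords{Von Neumann regular ring; realization problem; refinement monoid; almost unperforation; interpolation group; Grothendieck group.}

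\begin{document}

\begin{abstract}
Given a countable field $\BK$, we prove that every countable, almost unperforated, conical refinement monoid is the monoid of finitely generated projective modules over a von Neumann regular $\BK$-algebra. This solves the Realization Problem for all almost unperforated monoids, tame or wild. The restriction on the field cannot be removed. As consequences: (a) every countable almost unperforated interpolation group with order-unit, with or without torsion, is the ordered Grothendieck group of a unit-regular algebra; (b) every countable conical refinement monoid becomes realizable once an integer $n\ge2$ is inverted; (c) the Murray--von Neumann monoid of a separable $C^*$-algebra with real rank zero and strict comparison is the monoid of a regular ring.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The isomorphism classes of finitely generated projective right modules over a ring $R$ form a commutative monoid $\CV(R)$. (If $R$ has no identity, one uses equivalence classes of idempotent matrices.) This monoid is \emph{conical}: $a+b=0$ forces $a=b=0$. If $R$ is von Neumann regular, it is also a \emph{refinement monoid}: whenever $a_1+a_2=b_1+b_2$, there are $c_{ij}$ with $a_i=c_{i1}+c_{i2}$ and $b_j=c_{1j}+c_{2j}$ \cite[Theorem 2.8]{Gbook}. Goodearl asked in \cite{Gprob} which monoids arise from regular rings. Wehrung \cite{Wnon} found a conical refinement monoid of cardinality $\aleph_2$ which does not, and the question took the following form (see \cite{Ara}).

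\smallskip
\textbf{Realization Problem.} \emph{Is every countable conical refinement monoid isomorphic to $\CV(R)$ for some regular ring $R$?}
\smallskip

Its cancellative case asks which interpolation groups are the group $\KO(R)$ of a unit-regular ring. Countable dimension groups are realized by the theorems of Elliott \cite{Ell} and of Effros, Handelman and Shen \cite{EHS}. Baccella \cite{Bac}, whose paper was our starting point, realized a class of dimension groups of unbounded cardinality, namely the restricted Hahn powers of $\mathbb Z$ by posets with a finite cofinal subset.

Without cancellation, positive answers were given for purely infinite simple monoids \cite{AGP}, for graph monoids \cite{AB}, and for finitely generated monoids by Ara, Bosa and Pardo \cite{ABP}. Most recently Ara, Bosa, Cantier, Pardo and Vilalta \cite{ABCPV} treated the countable super adaptable monoids. These results hold over every field. All the monoids involved are \emph{tame}, that is, direct limits of finitely generated refinement monoids, and hence they are unperforated \cite{AGtame}. Much less is known about the remaining, \emph{wild}, monoids. Regular rings with wild monoids were built by Moncasi \cite{Mon}, by Chuang and Lee \cite{CL} and by Goodearl \cite{Gtor}, and some specific wild monoids were realized by Ara and Goodearl \cite{AGwild}.

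Write $a\le b$ if $b=a+c$ for some $c$. A monoid is \emph{almost unperforated} if $(n+1)a\le nb$, for some $n\ge1$, implies $a\le b$. This is the monoid form of strict comparison. We show that this one condition suffices.

\smallskip
\textbf{Main Theorem.} \emph{Let $\BK$ be a countable field. Every countable, almost unperforated, conical refinement monoid is isomorphic to $\CV(R)$ for some regular $\BK$-algebra $R$.}
\smallskip

Over countable fields this contains the realization results for countable monoids quoted above. It requires no finite generation, no cancellation and no condition on ideals, and it allows torsion. It is false over uncountable fields. The Realization Problem for monoids which are not almost unperforated is not settled here.

The algebra $R$ comes from a direct limit of universal constructions in the style of Bergman \cite{Ber}. We never adjoin a quasi-inverse freely, since that would create projective modules of unknown class. Instead we specialize the generators until a given element becomes regular. The idea of treating the elements one at a time over a countable field is present, for polynomials in one variable, in \cite{CL,Gtor,AGwild}. The new point is a way to do this for arbitrarily many noncommuting generators.

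The first section contains the monoid theory we need. In the second we introduce the presentations and the moves which specialize them. In the third we convert a morphism into a linear network, and we show how to cut single coordinates off from the rest of the network. The fourth section uses almost unperforation to route the generators through such coordinates. What remains is reduced in the fifth section to matrix pencils in one variable. In the sixth section we pass to the limit and draw the consequences.

\section{Almost unperforated refinement monoids.}

Throughout, $M$ is an almost unperforated conical refinement monoid. For $z\in M$ we set $\gen z=\{x\mid x\le nz\text{ for some }n\}$. We use freely two consequences of refinement. If $a\le\sum b_k$, then $a=\sum a_k$ with $a_k\le b_k$. Also, finitely many decompositions of one element have a common refinement. Almost unperforation gives at once:
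\begin{equation}\label{small}
\text{if $(q+1)Lt_k\le z$ for $k=1,\dots,q$, then $L(t_1+\dots+t_q)\le z$.}
\end{equation}

The first part of the next lemma is due to Wehrung \cite{Winj}.

\begin{lem}\label{ref}
Let $k,m,n$ be positive integers.
\begin{enumerate}
\item If $a+c=b+c$, there are $h,u,v$ such that $a=h+u$, $b=h+v$, $u+c=v+c$, $nu\le c$ and $nv\le c$. In particular $a+v=b+u$.
\item If $mka\le z_1+\dots+z_m$, then $a=a_1+\dots+a_m$ with $ka_j\le z_j$.
\item If $h\le nx$ and $h\le ny$, there is $g$ with $g\le x$, $g\le y$ and $h\le 2n^2g$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Refinement gives $a=h_1+a_1$, $b=h_1+b_1$ and $c=a_1+c_1=b_1+c_1$. Repeat with the last equality. After $n$ steps
\[
c=a_1+\dots+a_n+c_n=b_1+\dots+b_n+c_n,
\]
where the $a_j$ and the $b_j$ decrease and $a_n+c_n=b_n+c_n$. Take $u=a_n$ and $v=b_n$.

(2) Decompose each of the $mk$ copies of $a$ along the $z_j$ and take a common refinement. This gives $a=\sum a_\tau$, indexed by the maps $\tau\colon\{1,\dots,mk\}\to\{1,\dots,m\}$, with $\sum_\tau|\tau^{-1}(j)|\,a_\tau\le z_j$. Assign each $\tau$ to a value $j$ which it takes at least $k$ times.

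(3) The element $h$ is a sum of $n^2$ elements, each below both $x$ and $y$. So it suffices to show that, if $g,h'\le x,y$, then there is $g'\le x,y$ with $g\le g'$ and $h'\le2g'$. Write $x=g+x'$ and $y=g+y'$. Then $h'=\alpha+\beta+\gamma$ with $\alpha,\beta\le g$ and $\gamma\le x',y'$. Take $g'=g+\gamma$.
\end{proof}

The next lemma says that $M$ is \emph{separative}. For unperforated monoids this is a result of Chen \cite{Chen}. The last step of the proof is as in \cite[Lemma 2.1]{AGOP}.

\begin{lem}\label{sep}
If $a+c=b+c$ and $c\in\gen a\cap\gen b$, then $a=b$. Consequently, if $a+c=b+c$ and $c\in\gen z$, then $a+z=b+z$.
\end{lem}
\begin{proof}
Suppose that $a+2y=b+2y$. Apply Lemma \ref{ref}(1) to $(a+y)+y=(b+y)+y$. It gives $a+y+v=b+y+u=b+y+v$ with $3v\le y$. Thus
\begin{equation}\label{almost}
a+2y=b+2y\ \Longrightarrow\ a+y+v=b+y+v\text{ for some $v$ with }3v\le y.
\end{equation}
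If $a+3y=b+3y$, two applications of \eqref{almost} give $a+y+v+v'=b+y+v+v'$, and $v+v'\le y$ by \eqref{small}. Hence
\begin{equation}\label{three}
a+3y=b+3y\ \Longrightarrow\ a+2y=b+2y.
\end{equation}
In \eqref{almost} write $y=y'+2v$. Then $(a+y')+3v=(b+y')+3v$, and \eqref{three} gives $a+y=b+y$. So $a+2y=b+2y$ implies $a+y=b+y$.

Finally, an element of $\gen a\cap\gen b$ is a sum of elements lying below both $a$ and $b$. By what we have proved, these can be cancelled one at a time.
\end{proof}

\section{Realizing the monoid $M$: the main frame.}

Until Section \ref{last} the field $\BK$ is algebraically closed.

\begin{settings}
We consider finite sets of \emph{types}, each type $i$ having a nonzero \emph{value} $d(i)\in M$. An \emph{object} is a finite formal direct sum of types, and $d$ is extended additively. A \emph{scalar morphism} is a matrix over $\BK$ whose entries between distinct types vanish. So objects and scalar morphisms form the semisimple category of finite dimensional spaces graded by the types.

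A \emph{substitution} replaces each type by an object of the same value, over a new set of types. A new type whose prescribed value is $0$ is simply omitted. A \emph{subdivision} is a substitution in which each new type is used only once. If $d(X)=\sum a_k$, then after a subdivision of the types occurring in $X$ its summands can be grouped so that $X=\bigoplus X_k$ with $d(X_k)=a_k$. Indeed, refinement decomposes the value of each summand of $X$, and for each type we take a common refinement over its occurrences. We do this without further mention.
\end{settings}

\begin{lem}\label{shrink}
Let $A,B$ be objects with $d(A),d(B)\in\gen z$ and $d(A)+z=d(B)+z$, and let $L\ge1$. After a substitution for the types occurring in $A\oplus B$, we have $A=C\oplus A'$ and $B=C\oplus B'$, where $Ld(A')\le z$ and $Ld(B')\le z$.
\end{lem}
\begin{proof}
Let $n\ge1$ bound the multiplicities of the types in $A$ and in $B$. Choose $m\ge1$ with $2n^2d(A)+z\le mz$, and put $q=L(m+1)$. We make $q$ substitutions. Let $A_k,B_k$ be what is left after $k$ of them, once all common summands are removed, and let $a_k,b_k$ be their values. By Lemma \ref{sep}, $a_k+z=b_k+z$. Assume inductively that the multiplicities in $A_k$ and $B_k$ are at most $n$.

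By Lemma \ref{ref}(1), $a_k=h+u_k$ and $b_k=h+v_k$, where $(q+1)u_k\le z$ and $(q+1)v_k\le z$. Let $s$ range over the distinct types of $A_k$ and $t$ over those of $B_k$. By Lemma \ref{ref}(3) there is $g_k$, below both $\sum d(s)$ and $\sum d(t)$, with $h\le2n^2g_k$. Write $g_k=\sum g_{st}$ with $\sum_tg_{st}\le d(s)$ and $\sum_sg_{st}\le d(t)$. Introduce types $[s,t]$ of value $g_{st}$ and substitute
\[
s\mapsto s'\oplus\bigoplus_t[s,t],\qquad t\mapsto t'\oplus\bigoplus_s[s,t],
\]
where $s',t'$ carry the remaining values. The multiplicities are still at most $n$, and each $[s,t]$ occurs on both sides. Hence $a_{k+1}+g_k\le a_k$ and $b_{k+1}\le b_k$. Using \eqref{small},
\[
qa_q\le\sum_{k<q}a_k\le2n^2\sum_{k<q}g_k+\sum_{k<q}u_k\le2n^2d(A)+z\le mz .
\]
By almost unperforation $La_q\le z$. In the same way $Lb_q\le z$.
\end{proof}

\begin{definition}
A \emph{relation} consists of an object $Z$, a finite set $\Lambda\subset\BK$, and a pair of objects $(A_\la,B_\la)$ for each $\la\in\Lambda$. We put
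\[
P=Z\oplus\bigoplus_\la A_\la,\qquad Q=Z\oplus\bigoplus_\la B_\la .
\]
Given $\xi\colon P\to Q$, we denote by
\[
\xi_\la\colon Z\oplus A_\la\longrightarrow Z\oplus B_\la
\]
the corresponding block of $\xi$, with $\la1_Z$ subtracted from its $(Z,Z)$ entry.

A \emph{presentation} $\Pi$ is a finite set of types together with a finite list of relations. The additive $\BK$-category $\CA(\Pi)$ is obtained from the scalar category by freely adjoining, for each relation, a morphism $\xi\colon P\to Q$ and inverses of all the $\xi_\la$. It has no new objects. A \emph{specialization} is a $\BK$-linear functor $\CA(\Pi)\to\CA(\Pi')$ which preserves the values of objects.

The occurrences of types in $P$ and in $Q$ are the \emph{input ports} and the \emph{output ports} of the relation. Each summand of the \emph{loop object} $Z$ gives one port of each kind, and we call this pair a \emph{loop}. The pair $(A_\la,B_\la)$ is the \emph{border} at $\la$, and $Z\oplus A_\la$, $Z\oplus B_\la$ are its \emph{sides}. A border is \emph{balanced} if its sides have the same value. A relation or a presentation is balanced if all its borders are. A relation with $Z=0$ and one border $(A,B)$ is the \emph{free isomorphism} $(A,B)$.
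\end{definition}

We use the following specializations, called \emph{moves}. A single move need not preserve balance, and we check balance at the end of each construction.

\smallskip
(M1) \emph{Substitution}, applied to all relations.

\smallskip
(M2) \emph{Change of basis.} We compose $\xi$ with scalar automorphisms of some $A_\la$ and $B_\la$.

\smallskip
(M3) \emph{Splitting.} If $Z=Z'\oplus Z''$, $A_\la=A'_\la\oplus A''_\la$ and $B_\la=B'_\la\oplus B''_\la$, we replace the relation by two and put $\xi=\xi'\oplus\xi''$. If $Z''=0$, we may take $\xi''$ to be the direct sum of the free isomorphisms $(A''_\la,B''_\la)$. If moreover $A''_\la=B''_\la$ for all $\la$, we may take $\xi''=1$; this is \emph{cancellation}. If instead all $A''_\la$ and $B''_\la$ vanish, we may take $\xi''$ to be a scalar outside $\Lambda$; this \emph{closes} the loops of $Z''$.

\smallskip
(M4) \emph{Resonator.} Let $\la\in\Lambda$. Let $\chi(t)=\sum_k\chi_k(t-\la)^k$ be a polynomial which vanishes on $\Lambda\setminus\{\la\}$ but not at $\la$, and let $n>\deg\chi$. If $Z=Z'\oplus Y^n$, we replace $Z$ by $Z'$ and the border at $\la$ by $(A_\la\oplus Y,B_\la\oplus Y)$. With $\xi'$ the new generator, we put
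\begin{equation}\label{reson}
\begin{gathered}
\xi(p,x_0,\dots,x_{n-1})=(q,\ \la x_0+x_1,\dots,\la x_{n-1}+x_n),\\
\text{where}\quad(q,x_n)=\xi'\Bigl(p,\sum_k\chi_kx_k\Bigr).
\end{gathered}
\end{equation}
(Formulas with elements are shorthand for matrices. This one is the controller canonical form of linear systems theory.) We must check that $\xi_\mu$ is invertible for $\mu\in\Lambda$. Its components $(\la-\mu)x_k+x_{k+1}$, for $k<n-1$, eliminate $x_1,\dots,x_{n-1}$. The Schur complement is
\[
(p,x_0)\mapsto\bigl(q-\mu p_{Z'},\ x_n-(\mu-\la)^nx_0\bigr),\qquad(q,x_n)=\xi'(p,\chi(\mu)x_0),
\]
with $p$ restricted to $Z'\oplus A_\mu$ and $q$ projected to $Z'\oplus B_\mu$. For $\mu=\la$ this is $\xi'_\la$ up to a scaling. For $\mu\ne\la$ it is triangular with diagonal entries $\xi'_\mu$ and $-(\mu-\la)^n$.

\smallskip
(M5) \emph{Merging.} Suppose that several relations, with generators $\xi^{(k)}$ and sets $\Lambda_k$, have the same single type $W$ as loop object. Choose $s_k\in\BK$ so that the sets $\Lambda_k+s_k$ are disjoint. Form one relation with loop object $W$, whose border at $\la+s_k$ is that of $\xi^{(k)}$ at $\la$. Send $\xi^{(k)}$ to the corresponding block of the new generator, minus $s_k1_W$.

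\smallskip
(M6) We may add to $\Lambda$ a point with border $(0,0)$. We may also regard a free isomorphism $(C\oplus A,C\oplus B)$ as the relation with loop object $C$, $\Lambda=\{0\}$ and border $(A,B)$.

\smallskip
We recall Bergman's theorem \cite[Theorem 5.2]{Ber}. If one universally adjoins to a $\BK$-algebra $S$ an isomorphism between nonzero finitely generated projective modules $P$ and $Q$, then the monoid of the new algebra is the quotient of $\CV(S)$ by the relation $[P]=[Q]$.

\begin{pro}\label{control}
If $\Pi$ is balanced, then isomorphic objects of $\CA(\Pi)$ have the same value.
\end{pro}
\begin{proof}
If all relations are free isomorphisms, this follows from Bergman's theorem, starting from a product of copies of $\BK$ indexed by the types.

In general, let $N$ be large and replace each type $i$ by $i^N$. In each relation apply a resonator with $Y=Z$ at every $\la$, close the remaining loops, and split. We obtain the free isomorphisms $(A_\la^N\oplus Z,B_\la^N\oplus Z)$, which are balanced. So, if $x$ and $y$ are the values of isomorphic objects of $\CA(\Pi)$, then $Nx=Ny$ for all large $N$. Hence $x+Nx=y+Nx$ with $Nx\in\gen x\cap\gen y$, and Lemma \ref{sep} gives $x=y$.
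\end{proof}

\section{Realizing the monoid $M$: networks and isolated ports.}

For morphisms of $\CA(\Pi)$, write $f\sim g$ if $f\oplus1=E(g\oplus1)F$ for some identity morphisms and some isomorphisms $E,F$. We call $f$ \emph{split} if $f\sim g$ with $g$ scalar. A scalar morphism has the form $1\oplus0$ in suitable bases. So a split morphism $f$ has a kernel and satisfies $f=ff'f$ for some $f'$.

A \emph{network} consists of some of the relations, called \emph{active}, a finite dimensional space $V_j$ for each of them, and a scalar subobject
\[
\Theta\subset\bigoplus_j(P_j\oplus Q_j)\otimes V_j .
\]
It defines the morphism
\[
r_\Theta\colon\Theta\longrightarrow\bigoplus_jQ_j\otimes V_j,\qquad(p_j,q_j)_j\mapsto\bigl(q_j-(\xi_j\otimes1)p_j\bigr)_j .
\]
From now on ports, loops and borders are those of active relations. Inactive relations are only carried along by substitutions. Write $V_\pi=V_j$ if $\pi$ is a port of the $j$-th relation. To give $\Theta$ is to give, for each type $i$, a subspace $\Theta_i\subset\prod V_\pi$, where $\pi$ ranges over the ports of type $i$.

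The second part of the next lemma is Higman's linearization trick.

\begin{lem}\label{linear}
\begin{enumerate}
\item Let $\epsilon,u_j,v_j$ be scalar morphisms with domain $H$. Then
\begin{equation}\label{form}
x\mapsto\bigl(\epsilon x,\ (v_jx-(\xi_j\otimes1)u_jx)_j\bigr)
\end{equation}
is equivalent to the direct sum of a scalar morphism and $r_\Theta$, where $\Theta=\{(u_jx,v_jx)_j\mid\epsilon x=0\}$.
\item Every morphism of $\CA(\Pi)$ is equivalent to one of the form \eqref{form}.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $H=H_1\oplus H_2\oplus H_3$, where $H_2\oplus H_3=\ker\epsilon$ and $H_2$ is the common kernel of $\epsilon$ and all $u_j,v_j$. On $H_1$ the morphism $\epsilon$ is left invertible, so row operations clear the other components there. On $H_2$ everything vanishes, and $H_3\cong\Theta$.

(2) Write $f$ as an expression in scalar morphisms, the generators and the adjoined inverses, and work from the inside out. Replace a subexpression $\xi x$ by a new variable $y\in Q$, and add the component $y-\xi x$. Replace a subexpression $\xi_\la^{-1}x$ by a new variable $y\in Z\oplus A_\la$; add also a variable $y'\in\bigoplus_{\mu\ne\la}B_\mu$ and the component $x+\la y_Z+y'-\xi y$. The new components form a triangular system in the new variables, with invertible diagonal. Its Schur complement is $f$.
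\end{proof}

Each move takes $r_\Theta$ to a morphism equivalent to one of the form \eqref{form}. So it produces a new network $\Theta'$, and the image of $r_\Theta$ is split as soon as $r_{\Theta'}$ is. The new network is described as follows.
\begin{itemize}
\item After a substitution, the space of a new type is the direct sum of one copy of $\Theta_i$ for each time it occurs in the replacement of $i$.
\item A change of basis transforms the coordinates. Splitting into new relations and (M6) leave $\Theta$ as it is.
\item Cancellation sets the output coordinate equal to the input coordinate, and closing a loop sets it equal to a scalar multiple of it. Both coordinates are then forgotten.
\item A resonator requires the $n$ loops to carry the pairs $(x_k,\la x_k+x_{k+1})$, for $0\le k<n$. They are replaced by an input coordinate $\sum\chi_kx_k$ and an output coordinate $x_n$.
\item Merging uses the space $\bigoplus V_k$. In the summand $V_k$, the border ports coming from the other relations have zero inputs and unconstrained outputs, and the loop coordinates $(x,y)$ become $(x,y+s_kx)$.
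\end{itemize}

\begin{definition}
A port $\pi$ of type $i$, belonging to a border, is \emph{isolated} if $\Theta_i=D\oplus\Theta_i'$, where $D\subset V_\pi$ and $\Theta'_i$ lies in the other coordinates. A border is \emph{quiet} if each of its ports is isolated and is the only port of its type. Otherwise it is \emph{noisy}.
\end{definition}

An isolated port gives isolated ports under substitution, splitting and merging. It stays isolated under any move which does not involve its coordinate.

\begin{lem}\label{drop}
Each of the following can be achieved by a specialization. The relations which become inactive are balanced, and the other isolated ports remain isolated.
\begin{enumerate}
\item An isolated port can be \emph{detached}, that is, replaced by an isolated port with the same space $D$ whose type is new and has the same value.
\item A balanced free isomorphism whose output ports, or whose input ports, are all isolated can be made inactive.
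\item Let $(A\oplus Y,B\oplus Y^*)$ be a balanced free isomorphism, where the ports of $Y$ and $Y^*$ are isolated, $d(Y)=d(Y^*)=e$ and $d(A),d(B)\in\gen e$. Then it can be made inactive.
\end{enumerate}
In {\rm(2)} and {\rm(3)} one substitutes only for types occurring in the relation.
\end{lem}
\begin{proof}
(1) Compose the generator, at that port, with a free isomorphism $\psi$ between the old type and the new one. The isomorphism $\psi\otimes1$ respects $D$, so it can be absorbed into the domain and the codomain of $r_\Theta$. Thus $\psi$ is inactive.

(2) Suppose that the output ports are isolated. Split the relation into balanced free isomorphisms, one for each output port. For such a piece $\psi\colon A\to B$ we have $\Theta=(B\otimes D)\oplus\Theta'$. The corresponding component of $r_\Theta$ is $y-(\psi\otimes1)p$, with $y\in B\otimes D$. Put $y=(\psi\otimes1)y'$ and multiply this component by $\psi^{-1}\otimes1$. It becomes the scalar component $y'-p$, so Lemma \ref{linear}(1) removes $\psi$. The case of input ports is symmetric.

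(3) Apply Lemma \ref{shrink} with $z=e$ and $L=2$, and cancel $C$. Let $a,b$ be the values of $A',B'$. Then $e=a+w$ with $a\le w$, so $e\in\gen w$. Lemma \ref{sep} gives $e=a+w=b+w$. Write $Y^*=Y^*_1\oplus Y^*_2$, with values $a$ and $w$. Split the relation into the balanced pieces $(A',Y_1^*)$ and $(Y,B'\oplus Y_2^*)$, and apply (2) to each.
\end{proof}

We need two ways of creating isolated ports. The first works in any network. Two ports are \emph{opposite} if they are an input and an output of the same border. By a \emph{vertex} $\kappa$ we mean a finite set of ports, each labelled as an input or an output of some border, together with a subspace $\Theta_\kappa\subset\prod V_\pi$.

\begin{lem}\label{tree}
Let $\mathcal K$ be a finite set of vertices such that each port $\pi$ of a member of $\mathcal K$ has an opposite port $\pi^*$ in a member of $\mathcal K$. Let $\pi_0$ be one of these ports. Then there is a finite family of copies of members of $\mathcal K$ with the following property. If the ports and the space of a type $G$ are the direct sum of this family, then changes of basis and cancellations among the ports of $G$ make a copy of $\pi_0$ isolated.
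\end{lem}
\begin{proof}
Build a rooted tree of vertices, each with a distinguished \emph{entry port}. The root is the vertex of $\pi_0$, with entry port $\pi_0$. To each non-entry port $\pi$ attach, by an edge, a new copy of the vertex of $\pi^*$ with entry port $\pi^*$. A \emph{labelling} chooses an element of $\Theta_\kappa$ at each vertex so that the two coordinates on each edge agree.

For a port $\pi$ of $\kappa\in\mathcal K$, put $D_0(\pi)=V_\pi$ and
\[
D_{k+1}(\pi)=\{\theta_\pi\mid\theta\in\Theta_\kappa,\ \theta_\sigma\in D_k(\sigma^*)\text{ for all ports }\sigma\ne\pi\text{ of }\kappa\}.
\]
These subspaces decrease with $k$, so from some $k_0$ on they have constant values $D(\pi)$. Hence there are linear maps $s_\pi\colon D(\pi)\to\Theta_\kappa$ such that $s_\pi(v)_\pi=v$ and $s_\pi(v)_\sigma\in D(\sigma^*)$ for $\sigma\ne\pi$. Put $D=D(\pi_0)$. Applying the maps $s_\pi$ from the root outwards, each $v\in D$ determines a labelling of the whole tree. Its value on an edge $\varepsilon$ is $T_\varepsilon v$, for a linear map $T_\varepsilon$.

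For each border, the maps $T_\varepsilon$ on its edges lie in a finite dimensional space. So we can cut the tree at a depth $l\ge k_0$ for which, in every border, the maps on the remaining edges span all the others. Call \emph{leaves} the ports of the finite tree whose edges were cut. For a leaf $\alpha$ we have $T_\alpha=\sum_\varepsilon c_{\alpha\varepsilon}T_\varepsilon$, summed over remaining edges of the same border.

The vertices of the finite tree form the required family. Replace the coordinate $x_\alpha$ of each leaf by $x_\alpha-\sum c_{\alpha\varepsilon}x_\varepsilon$. Here $x_\varepsilon$ is the coordinate at the input end of $\varepsilon$ if $\alpha$ is an input, and at the output end otherwise. This is a change of basis. Then cancel the two ends of each edge.

The new space of $G$ consists of the root coordinates and modified leaf coordinates of the labellings of the finite tree. The root coordinate always lies in $D$, because $l\ge k_0$. For each $v\in D$, the labelling built above has root coordinate $v$, and all its modified leaf coordinates vanish. So the root port is isolated.
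\end{proof}

The second way applies to a single loop. By Kronecker's classification of matrix pencils \cite[Ch.~XII]{Gan}, a subspace $\Gamma\subset V\oplus V$ is a direct sum, along a decomposition of $V$, of indecomposable blocks of the following kinds. Here $J$ is a nilpotent Jordan block.
\begin{align*}
(\mu)\quad&\{(x,(\mu+J)x)\},\quad\mu\in\BK;\\
(\infty)\quad&\{(Jy,y)\};\\
(+)\quad&\{((u_1,\dots,u_k),(u_2,\dots,u_{k+1}))\};\\
(-)\quad&\{((u_1,\dots,u_{k-1},0),(0,u_1,\dots,u_{k-1}))\}.
\end{align*}
Fix such a decomposition and collect the blocks as
\[
V=\bigoplus_{\mu\in\BK}V_\mu\oplus V_\infty\oplus V_+\oplus V_- .
\]
We call $\mu\in\BK$ an \emph{eigenvalue} if $V_\mu\ne0$.

\begin{lem}\label{filter}
Let $\la\in\Lambda$ and $m=\dim V+1$. Let $\chi=\prod(t-\mu)^m$, where $\mu\ne\la$ ranges over the points of $\Lambda$ and the eigenvalues, and let $n=\deg\chi+m$. Suppose that the ports of a type $Y$ are $n$ loops of one relation and that $\Theta_Y=\Gamma^n$. After the resonator at $\la$, the input port and the output port of $Y$ are isolated, with respective spaces
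\begin{equation}\label{canon}
D_\la=V_\la\oplus V_+,\qquad D'_\la=\bigoplus_{\mu\ne\la}V_\mu\oplus V_\infty\oplus V_+ .
\end{equation}
\end{lem}
\begin{proof}
Put $\Gamma'=\{(x,y-\la x)\mid(x,y)\in\Gamma\}$. This shifts the eigenvalues by $-\la$ and preserves the other three kinds of blocks. The new space consists of the pairs $(\sum\chi_jx_j,x_n)$, where $(x_j,x_{j+1})\in\Gamma'$ for all $j<n$. We compute it on each block.

On a block $(\mu)$ the pair is $\bigl(\chi(\mu+J)x_0,(\mu-\la+J)^nx_0\bigr)$. If $\mu=\la$, the first entry is arbitrary and the second is zero. If $\mu\ne\la$, the reverse holds.

On a block $(\infty)$ of $\Gamma'$ we have $x_j=J^{n-j}x_n$. So the first entry is zero and the second is arbitrary.

On a block $(+)$ of $\Gamma'$ we have $x_j=(u_{j+1},\dots,u_{j+k})$ for an arbitrary sequence $u$. The two entries involve disjoint parts of $u$. Both are arbitrary, since $\chi_0\ne0$.

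On a block $(-)$ all the $x_j$ vanish, since $n\ge k$.
\end{proof}

\section{Realizing the monoid $M$: making the borders quiet.}

\begin{pro}\label{quiet}
Every network over a balanced presentation can be specialized to a network over a balanced presentation in which all borders are quiet.
\end{pro}
\begin{proof}
It suffices to lower the number of noisy borders. Let $(A,B)$ be a noisy border of a relation $\rho$ with loop object $Z$. Put $z=d(Z)$ and $p=d(Z\oplus A)$. Let $I$ be the set of types which do not occur in a quiet border, and write $x_i=d(i)$.

\smallskip
\emph{Step 1: the trees.} Fix a scalar for closing the loops of each relation, and a resonator for each noisy border. To each $i\in I$ we attach the following vertices:
\begin{itemize}
\item one copy of $i$, with all its loops closed;
\item for each loop of $i$ and each noisy border of the same relation, $n$ copies of $i$, with the resonator of that border applied to this loop and all other loops closed.
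\end{itemize}
All ports of these vertices lie in noisy borders. Their spaces depend only on the $\Theta_i$ and not on any values.

Call $S\subset I$ \emph{closed} if it satisfies two conditions. First, it contains a type occurring in $Z\oplus A$. Second, whenever a type of $S$ has a port in a noisy border, each side of that border contains a type of $S$. The vertices attached to a closed set satisfy the hypothesis of Lemma \ref{tree}, because a loop supplies both an input and an output through its resonator. For the same reason, their ports include an input and an output of $(A,B)$.

For each closed set choose two families as in Lemma \ref{tree}, one isolating an input of $(A,B)$ and the other an output. Let $N\ge1$ bound the number of copies of any one type used in any of these families. Let $m\ge1$ bound the number of summands of any side, and put
\[
T=m^{|I|},\qquad k=4N(T+1),\qquad L=4Tk .
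\]

\emph{Step 2: the small part.} Lemma \ref{shrink} provides a substitution $\sigma$, which we do not yet perform. Under it $A$ and $B$ become $C\oplus A_1$ and $C\oplus B_1$, where the values satisfy $7La_1\le p$ and $7Lb_1\le p$. With $c=d(C)$ we have $(a_1+c)+z=(b_1+c)+z$. Apply Lemma \ref{ref}(1) to this equality, and then to the resulting equality $(a_1+v_1)+c=(b_1+u_1)+c$. We obtain
\begin{equation}\label{flows}
u_1+z=v_1+z,\qquad u_2+c=v_2+c,\qquad a_1+v_1+v_2=b_1+u_1+u_2,
\end{equation}
with $7Lu_j\le p$ and $7Lv_j\le p$. Put $e=a_1+b_1+u_1+v_1+u_2+v_2$. By \eqref{small}, $Le\le p$.

\smallskip
\emph{Step 3: room for the trees.} We claim that $4e=\sum_se_s$, with at most $T$ terms, where for each $s$ there is a closed set $S_s$ such that $ke_s\le x_i$ for all $i\in S_s$. Zero terms are discarded.

We have $m^{|I|}k(4e)\le p$. So Lemma \ref{ref}(2) cuts $4e$ into at most $m$ pieces $e'$, each satisfying $m^{|I|-1}ke'\le x_i$ for some type $i$ of $Z\oplus A$. Suppose inductively that a piece $e'$ comes with a set $S$ such that $m^{|I|-|S|}ke'\le x_i$ for all $i\in S$. If $S$ is not closed, some $i\in S$ occurs in one side of a border whose other side $X$ contains no type of $S$. By balance $x_i\le d(X)$. So Lemma \ref{ref}(2) cuts $e'$ into at most $m$ pieces, and for each of them we can add a type of $X$ to $S$. This stops after at most $|I|$ rounds in all, which proves the claim.

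Put $y_i=2N\sum\{e_s\mid i\in S_s\}$. Then $y_i\in\gen e$ and $(T+1)2y_i\le Tx_i$. Hence $2y_i\le x_i$.

\smallskip
\emph{Step 4: building the trees.} Write $\sigma(i)=\bigoplus_tt^{\,g_{it}}$ and $w_t=d(t)$. Decompose each $2y_i\le\sum_tg_{it}w_t$ along the summands, and take a common refinement of the resulting decompositions of each $w_t$. This gives $w_t=w'_t+w''_t$ with
\[
w''_t\in\gen e,\qquad2y_i\le x''_i:=\sum_tg_{it}w''_t .
\]
In place of $\sigma$, perform the substitution $i\mapsto i''\oplus\bigoplus_t(t')^{g_{it}}$, where $d(t')=w'_t$ and $d(i'')=x''_i$. The type $i''$ has the same ports and the same space as $i$. The chosen border becomes $(C'\oplus\widehat A,C'\oplus\widehat B)$, where $C'$ is formed from the types $t'$ and
\[
c=d(C')+c'',\qquad d(\widehat A)=a_1+c'',\qquad d(\widehat B)=b_1+c'',\qquad c''\in\gen e .
\]

For each $s$ introduce two types of value $e_s$, one for each family chosen for $S_s$. Substitute them into the types $i''$ with the multiplicities which those families require. They use at most $y_i$ of the value of $i''$, so we can leave a remainder type of value at least $y_i$. On the new types of value $e_s$, close loops and apply resonators as in Step 1, and then apply Lemma \ref{tree}.

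Every other border is still balanced. Indeed, its two sides have lost summands of the same value. The old value of each side is at most twice the new one, thanks to the remainder types. So Lemma \ref{sep} applies. The quiet borders are still quiet.

\smallskip
\emph{Step 5: splitting the border.} Write $x\approx y$ if $x+h=y+h$ for some $h\in\gen e$. By Lemma \ref{sep}, if $x\approx y$ and $e\le x,y$, then $x=y$.

The relation $\rho$ now has a loop object $Z'$ with $z=d(Z')+z''$ and $z''\in\gen e$. The chosen border is $(C'\oplus A_2,C'\oplus B_2)$. The values $a_2,b_2$ of $A_2,B_2$ lie in $\gen e$, and they arise from $a_1,b_1$ by adding and removing equal amounts from $\gen e$. Hence \eqref{flows} gives
\[
a_2+v_1+v_2\approx b_2+u_1+u_2 .
\]
Each of $A_2$ and $B_2$ contains isolated ports of total value $4e$. So we can write
\[
A_2=U_1\oplus U_2\oplus A_3,\qquad B_2=U_1^*\oplus U_2^*\oplus B_3,
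\]
where $U_j,U_j^*$ consist of isolated ports, $d(U_j)=u_j+e$ and $d(U_j^*)=v_j+e$. We can also arrange that each of $A_3,B_3$ still contains isolated ports of total value $e$. The following equalities hold up to $\approx$, and therefore exactly:
\[
d(Z'\oplus U_1)=d(Z'\oplus U^*_1),\quad d(C'\oplus U_2)=d(C'\oplus U^*_2),\quad d(A_3)=d(B_3).
\]
Split off from $\rho$ the free isomorphisms $(C'\oplus U_2,C'\oplus U_2^*)$ and $(A_3,B_3)$, so that $\rho$ keeps the border $(U_1,U_1^*)$. By (M6), regard the first of them as a relation with loop object $C'$ and border $(U_2,U_2^*)$. Detach all ports of the $U_j$ and $U_j^*$, which makes these two borders quiet. Finally, make $(A_3,B_3)$ inactive by Lemma \ref{drop}(3). The presentation is balanced and has fewer noisy borders.
\end{proof}

\section{Realizing the monoid $M$: the loops.}

\begin{pro}\label{key}
Let $\Pi$ be a balanced presentation and let $f$ be a morphism of $\CA(\Pi)$. There is a specialization $\CA(\Pi)\to\CA(\Pi')$, with $\Pi'$ balanced, which sends $f$ to a split morphism.
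\end{pro}
\begin{proof}
By Lemma \ref{linear} and Proposition \ref{quiet}, we may assume that $f=r_\Theta$ and that all borders are quiet. Then a type which occurs in no border has only loops as ports. A relation without loops can be split into free isomorphisms and made inactive by Lemma \ref{drop}(2). We do so whenever one appears.

\smallskip
\emph{Step 1: extracting one loop.} Consider a relation with space $V$ and loop object $W\oplus Z_1$, where $W$ is a type. Let $w,z_1,a_\la,b_\la$ be the values of $W,Z_1,A_\la,B_\la$. Closing all the other loops on one copy of $W$ gives a subspace $\Gamma\subset V\oplus V$. For each $\la\in\Lambda$ take the resonator of Lemma \ref{filter}, and let $n_\la$ be its length.

Apply Lemma \ref{ref}(1) to $(a_\la+z_1)+w=(b_\la+z_1)+w$, and use \eqref{small}. We get elements $u_\la,v_\la$ with
\[
u_\la+w=v_\la+w,\qquad a_\la+v_\la+z_1=b_\la+u_\la+z_1,\qquad2\sum_\la n_\la(u_\la+v_\la)\le w .
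\]
Substitute $W\mapsto W'\oplus\bigoplus_\la Y_\la^{n_\la}$, where $d(Y_\la)=u_\la+v_\la$ and $w\le2d(W')$. Close all loops of the types $Y_\la$ except those coming from the chosen summand $W$, and apply the resonators to the latter. Let $Z_1'$ be $Z_1$ with $W'$ in place of $W$. The border at $\la$ gains an input and an output of value $u_\la+v_\la$. They are isolated, with the spaces \eqref{canon}. Detach them.

Now split the relation in two. The first part has loop object $W'$. Its border at $\la$ has values $(u_\la,v_\la)$ and is taken from the new ports. The second part has loop object $Z_1'$, and its border at $\la$ has values $(a_\la+v_\la,b_\la+u_\la)$. Since $w\le2d(W')$, Lemma \ref{sep} shows that these two relations and all the others are balanced. All borders are still quiet.

\smallskip
\emph{Step 2: one relation for each type.} Step 1 does not change the total number of loops. If $Z_1\ne0$, it increases the number of relations which have a loop. So after finitely many applications every loop object is a single type. Merge all relations with the same loop object. Then each type $W$ has at most one loop, and its space is a subspace $\Gamma\subset V\oplus V$.

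For each relation, add the eigenvalues of $\Gamma$ to $\Lambda$ by (M6), and apply Step 1 once more with $Z_1=0$. The second part has no loops and becomes inactive. In the first part the loop still has the space $\Gamma$, and all ports of the border at $\la$ have the spaces \eqref{canon}.

\smallskip
\emph{Step 3: the blocks.} The morphism $r_\Theta$ is now a direct sum over the relations and, for each relation, over the Kronecker blocks of $\Gamma$. Denote the loop type again by $W$, and the $(W,W)$ entry of $\xi$ by $\delta$. An unconstrained output coordinate removes the corresponding component of $r_\Theta$, up to equivalence. By \eqref{canon}, what remains on each block is the following.

On a block $(\mu)$ only the border at $\mu$ survives, and we get $1_W\otimes J-\xi_\mu\otimes1$. This is triangular with diagonal entries $-\xi_\mu$. It is invertible because $\mu\in\Lambda$.

On a block $(\infty)$ we get $1-\delta\otimes J$, which is invertible.

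On a block $(+)$ the codomain is $W^k$. The $j$-th component is $u_{j+1}-\delta u_j$, plus terms in the border inputs. The restriction to the variables $u_2,\dots,u_{k+1}$ is triangular and invertible. So the morphism is equivalent to a coordinate projection.

On a block $(-)$ the domain is $W^{k-1}$. The components in $W$ numbered $2,\dots,k$ are $u_{j-1}-\delta u_j$, with $u_k=0$. They form an invertible triangular matrix. So the morphism is equivalent to a coordinate inclusion.

Hence $r_\Theta$ is split.
\end{proof}

\section{The regular algebra. Grothendieck groups and other consequences.}\label{last}

\begin{theo}\label{main}
Let $\BK$ be a countable field and let $M$ be a countable, almost unperforated, conical refinement monoid. Then there is a countable regular $\BK$-algebra $R$ such that $\CV(R)\cong M$. If $u$ is an order-unit of $M$, then $R$ can be chosen unital, with $[R]$ corresponding to $u$.
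\end{theo}
\begin{proof}
We may replace $\BK$ by its algebraic closure, which is countable. Then every category $\CA(\Pi)$ is countable. Starting from the empty presentation, we build a sequence of specializations
\[
\CA(\Pi_0)\longrightarrow\CA(\Pi_1)\longrightarrow\cdots
\]
of balanced presentations. Each step performs one task of the following kinds.
\begin{enumerate}
\item For a nonzero $x\in M$, add a type of value $x$.
\item For two objects of equal value from an earlier stage, add a free isomorphism between their images.
\item For a morphism from an earlier stage, make its image split by Proposition \ref{key}.
\end{enumerate}
Each stage contributes countably many tasks, so a diagonal enumeration performs all of them. Functors preserve isomorphisms and split morphisms, if by the latter we mean morphisms equivalent to one of the form $1\oplus0$. So a completed task stays completed.

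Let $\CA$ be the direct limit. It is a countable additive $\BK$-category, and $d$ is defined on its objects. By (1), $d$ maps onto $M$. By (2) and Proposition \ref{control}, two objects are isomorphic exactly when they have the same value. By (3), every morphism $f$ satisfies $f=ff'f$ for some $f'$ and has a kernel. In particular idempotents split in $\CA$.

Put $R=\bigoplus_{X,Y}\operatorname{Hom}_\CA(X,Y)$, with the product given by composition. Every finite subset of $R$ lies in a corner $\operatorname{End}_\CA(X_1\oplus\dots\oplus X_n)$, so $R$ is regular. Since idempotents split, $\CV(R)$ is the monoid of isomorphism classes of objects of $\CA$, which is $M$.

If $u$ is an order-unit, choose $U$ with $d(U)=u$. Every object is a summand of a power of $U$. So $\operatorname{Hom}_\CA(U,-)$ is an equivalence from $\CA$ to the category of finitely generated projective modules over the regular algebra $\operatorname{End}_\CA(U)$.
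\end{proof}

\begin{cor}
Let $\BK$ be a countable field and let $(G,u)$ be a countable partially ordered abelian group with order-unit, whose positive cone is almost unperforated. Then $(G,u)\cong(\KO(R),[R])$ for some unit-regular $\BK$-algebra $R$ if and only if $G$ is an interpolation group.
\end{cor}
\begin{proof}
The group $G$ has interpolation exactly when $G^+$ has refinement. A unital regular ring is unit-regular exactly when $\CV(R)$ is cancellative \cite[Theorem 4.5]{Gbook}, and then $\CV(R)=\KO(R)^+$. Apply Theorem \ref{main} to $G^+$.
\end{proof}

The next consequence makes no comparison hypothesis. For a monoid $H$ and an integer $n\ge2$, let $H[1/n]$ be the direct limit of $H\to H\to\cdots$, where each map is multiplication by $n$.

\begin{cor}
For every countable conical refinement monoid $H$ and every $n\ge2$, the monoid $H[1/n]$ is realized by a regular algebra over any countable field.
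\end{cor}
\begin{proof}
The monoid $H[1/n]$ is a countable conical refinement monoid on which multiplication by $n$ is an automorphism. Suppose that $(k+1)a\le kb$. For large $j$, put $q=\lceil n^j/(k+1)\rceil$. Then $n^ja\le q(k+1)a\le qkb\le n^jb$, so $a\le b$.
\end{proof}

\begin{cor}
If $A$ is a separable $C^*$-algebra with real rank zero and strict comparison, then $\CV(A)\cong\CV(R)$ for some regular ring $R$.
\end{cor}
\begin{proof}
The monoid $\CV(A)$ is a countable conical refinement monoid \cite{AGOP}. In real rank zero, strict comparison is equivalent to almost unperforation of $\CV(A)$ (see the introduction of \cite{ABCPV}).
\end{proof}

\begin{re}
Theorem \ref{main} fails over every uncountable field. The wild monoid $\mathcal M$ of \cite{AGtame} is a countable unperforated conical refinement monoid, and it is not realized by any regular algebra over such a field \cite{AGwild}. In our proof the countability of $\BK$ is used only to enumerate the tasks. Proposition \ref{key} holds over every algebraically closed field.
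\end{re}

\end{document}
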